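\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\defn}[1]{{\bfseries\itshape{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\RE}{Re}

\title{Stability and equidistribution of equilibria of the $N$-vortex problem on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

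\begin{document}
\maketitle

\begin{abstract}
We study arbitrary equilibria of $N$ identical point vortices on the sphere, assuming neither symmetry nor minimality. We prove that the number $k$ of unstable modes controls the distribution of the vortices: the spherical cap discrepancy is $O(N^{-1/2}+k/N)$, the energy exceeds its minimum by $O(N+k^2\ln N)$, and large symmetry groups force many unstable modes. Stable equilibria, which include all local minimisers of the logarithmic energy, are shown to have separation, covering radius and $L^2$ cap discrepancy of optimal order. The polynomial vanishing at such an equilibrium has condition number at most $N^{(2+\sqrt2)/4+o(1)}$. Thus the bound of order $N$ that Shub and Smale proved for global minimisers, and that led to Smale's seventh problem, holds for every local minimiser.
\end{abstract}

\section{Introduction}

In suitable units, $N$ identical point vortices $v_1,\dots,v_N$ on the unit sphere $S^2\subset\mathbb{R}^3$ move according to
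\begin{equation}\label{eq:motion}
\dot v_j=-v_j\times\nabla_{v_j}H(v),\qquad H(v)=-\sum_{i<j}\ln|v_i-v_j| .
\end{equation}
The equilibria are the critical points of $H$, which is also the logarithmic energy of potential theory. They have been studied from two sides.

In vortex dynamics one constructs symmetric equilibria and settles their stability one family at a time; see \cite{Aref,LMR,CGGL}. Kurakin \cite{K} showed that the stable platonic solids are the tetrahedron, the octahedron and the icosahedron. Garc\'ia-Azpeitia \& Garc\'ia-Naranjo \cite{GG} found nonlinear oscillations around all five solids by discrete reduction, and determined the polygons, prisms and anti-prisms that are equilibria for arbitrary even $N$. Octahedral and icosahedral symmetry is treated by Pomaro \cite{Pom}. As $N$ grows, the dihedral equilibria concentrate on curves, a regime considered for a confined planar model in \cite{GH}. These works leave open what a stable equilibrium of many vortices must look like.

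In potential theory one studies the ground states, that is, the global minimisers of $H$, also called elliptic Fekete points. Dragnev \cite{Dr} proved that their mutual distances are at least $2/\sqrt{N-1}$, and Wolff bounded their cap discrepancy by $O(N^{-1/3})$; see Marzo \& Mas \cite{MM}. For ground states in the plane see \cite{AOC,RNS}, the second of which obtains errors of the order of the perimeter. The minimal energy $H_N$ is known up to $o(N)$ \cite{RSZ,BS,OAI}. Shub \& Smale \cite{ShSm} proved that a polynomial whose zeros form a ground state has condition number at most $\sqrt{N(N+1)}$, and that the bound remains polynomial in $N$ if the energy is $H_N+O(\ln N)$. This is the origin of Smale's seventh problem \cite{Sm}, which asks for such configurations in polynomial time; see \cite{Kab} for recent progress. Well-conditioned polynomials \cite{BEMO} and sets of optimal $L^2$ cap discrepancy \cite{BMO} have since been obtained by special constructions.

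The results on ground states just quoted rely on global minimality. This is a serious restriction. Experiments on the related Thomson problem indicate that the number of local minima grows exponentially with $N$ \cite{EH}, and a descent method can only be expected to return one of them.

\subsection*{Goals of the paper}

We ask what the linear stability properties of an equilibrium imply, on their own, about the positions of its vortices. We seek an answer that is valid for all $N$ and all equilibria. In particular, we want to know whether the good properties expected of ground states require global minimality.

\subsection*{Summary of results}

The linearisation of \eqref{eq:motion} at an equilibrium has only real and imaginary eigenvalues. The number $k$ of positive ones equals the Morse index of $H$ (Proposition \ref{prop:spectrum}). Theorem \ref{th:index} states that, for every equilibrium and every spherical cap $D$ of radius $r$,
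\[
\left|\#\{j: v_j\in D\}-N\frac{\operatorname{area}(D)}{4\pi}\right|\le C\big(1+r\sqrt N+k\big),\qquad H(v)-H_N\le C\big(N+k^2\ln N\big),
\]
where $C$ is universal. So any macroscopic departure from the uniform distribution makes a fixed proportion of all modes unstable. The theorem also gives $1+k\ge C^{-1}\min(|K|^2,N)$ for an equilibrium with symmetry group $K$. Hence only finitely many types of symmetry occur among stable equilibria, over all values of $N$ together.

Theorem \ref{th:stable} concerns the case $k=0$. For every such equilibrium:
\begin{enumerate}
\item the mutual distances are at least $2/\sqrt{N-1}$, and every point of $S^2$ is within $C/\sqrt N$ of a vortex;
\item the $L^2$ cap discrepancy has the optimal order $N^{-3/4}$, and the vortices form an equal weight cubature rule of optimal order for the Sobolev space $H^2(S^2)$;
\item the associated polynomial has condition number at most $N^{(2+\sqrt2)/4+o(1)}$, where $(2+\sqrt2)/4<0.86$.
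\end{enumerate}
Consequently, for large $N$, the gradient flow of $H$ leads from almost every initial configuration to a polynomial with condition number less than $N$ (Corollary \ref{cor:flow}). Item (ii) proves part of the behaviour observed numerically for minimal logarithmic energy points in \cite{BSSW}.

The proofs have three ingredients. A commutator identity for the Hessian shows that all but $O(k)$ vortices have a regular neighbourhood. A divergence identity of Bochner type extends this local information to the velocity field on the whole sphere. Finally, stability against long shear waves bounds the mean stress of the configuration by an explicit constant, which gives the exponent in (iii).

Several of the tools are adapted from other settings. The first step uses the low displacement rank of Cauchy-like matrices \cite{KKM} and the moment cancellation of multipole methods \cite{GR}. The second is related to maximum principles for the gradient \cite{Sperb}. The use of a stress tensor for vortex equilibria, and the idea of passing stability to a limit, come from Ginzburg--Landau theory \cite{SS,Ser}. The wave computation extends to arbitrary configurations the one made by Tkachenko \cite{Tk} for lattices.

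\subsection*{Future work}

We do not bound the time that descent needs to converge, and our results do not solve Smale's seventh problem. We also do not count the stable equilibria. It would be interesting to know whether the exponent in (iii) can be lowered to the optimal value $1/2$, and to treat relative equilibria and unequal strengths.

\subsection*{Structure of the paper}

Section \ref{sec:prelim} fixes the notation and describes the linearised equations. General equilibria are treated in Section \ref{sec:index} and stable ones in Section \ref{sec:stable}. The bound on the mean stress is proved in Section \ref{sec:stress}.

\section{Preliminaries: the stream function and the linearised equations}\label{sec:prelim}

Throughout, $N\ge3$ and $v=(v_1,\dots,v_N)$ is an equilibrium of \eqref{eq:motion}, with set of vortices $V$. Distances are Euclidean distances in $\mathbb{R}^3$. The cap $D(x,r)=\{y\in S^2:|x-y|\le r\}$, $0<r\le 2$, has area $\pi r^2$. We write $dA$ for the area measure and $\sigma=dA/4\pi$. The letter $C$ denotes universal constants, and $a\lesssim b$ means $a\le Cb$. We set
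\[
\eps=\frac1{40\sqrt N},\qquad c_N=\frac{N-1}{4},\qquad \kappa=\ln2-\frac12 .
\]

\paragraph{The stream function.} The Green function $G(x,y)=\kappa-\ln|x-y|$ has mean zero in each variable and satisfies $|\nabla_x^lG|\lesssim|x-y|^{-l}$ for $l=1,2,3$. Let
\[
U(x)=\sum_{j=1}^N G(x,v_j),\qquad U_j(x)=U(x)-G(x,v_j).
\]
Then $\int U\,dA=0$ and
\begin{equation}\label{eq:poisson}
\Delta U=\frac N2-2\pi\sum_j\delta_{v_j}.
\end{equation}
The speed of the fluid is $|\nabla U|$, and the equilibrium condition reads $\nabla U_j(v_j)=0$ for all $j$.

\paragraph{The Hessian.} Let $z$ be a stereographic coordinate in which no vortex is at infinity, and put $\rho=(1+|z|^2)/2$. Then $|v_i-v_j|=|z_i-z_j|/\sqrt{\rho_i\rho_j}$, so that
\[
H=-\sum_{i<j}\ln|z_i-z_j|+\frac{N-1}{2}\sum_j\ln\rho_j .
\]
The equilibrium equations are
\begin{equation}\label{eq:equil}
\sum_{i\ne j}\frac1{z_j-z_i}=w_j,\qquad w_j:=\frac{(N-1)\bar z_j}{1+|z_j|^2}.
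\end{equation}
We identify $u\in\C^N$ isometrically with the tangent vector $\delta z_j=\rho_ju_j$. Differentiating twice gives
\begin{equation}\label{eq:hess}
d^2H(u,u)=c_N\sum_j|u_j|^2+\RE\sum_{i,j}A_{ij}u_iu_j ,
\end{equation}
where $A$ is the complex symmetric matrix with entries
\begin{equation}\label{eq:A}
A_{ij}=-\frac{\rho_i\rho_j}{(z_i-z_j)^2}\quad(i\neq j),\qquad A_{jj}=\sum_{i\ne j}\frac{\rho_j^2}{(z_i-z_j)^2}-c_N\bar z_j^2 .
\end{equation}
A change of stereographic coordinate multiplies each $u_j$ by a unit complex number. Hence the moduli of the entries of $A$ and its singular values $a_1\ge\dots\ge a_N$ are intrinsic. Note that $|A_{ij}|=|v_i-v_j|^{-2}$ for $i\ne j$, and that $\nabla^2U_j(v_j)$ has eigenvalues $c_N\pm|A_{jj}|$.

The next proposition is the spherical version of a result of Roberts \cite{Rob}.

\begin{proposition}\label{prop:spectrum}
The eigenvalues of the linearisation of \eqref{eq:motion} at $v$ are $\pm(a_l^2-c_N^2)^{1/2}$, $l=1,\dots,N$. The number of positive eigenvalues and the Morse index of $H$ at $v$ both equal $\#\{l:a_l>c_N\}$.
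\end{proposition}

\begin{proof}
By the Takagi factorisation, there are unitary coordinates $p_l+iq_l$ on $\C^N$ in which \eqref{eq:hess} becomes $\sum_l(c_N+a_l)p_l^2+(c_N-a_l)q_l^2$. Unitary coordinates are symplectic, so the linearised system splits into $N$ planar systems with the stated eigenvalues.
\end{proof}

\begin{definition}
The number $k=\#\{l:a_l>c_N\}$ is the \defn{index} of $v$. We call $v$ \defn{stable} if $k=0$, that is, if $\|A\|\le c_N$.
\end{definition}

This is the weakest usual notion of stability. It covers all local minimisers of $H$, degenerate or not.

\paragraph{Counting singular values.} Let $\cN(B,\lambda)$ be the number of singular values of a matrix $B$ that exceed $\lambda$. It does not increase when we pass to a submatrix or multiply by a contraction. Moreover,
\begin{equation}\label{eq:count}
\cN(B+B',\lambda+\lambda')\le\cN(B,\lambda)+\cN(B',\lambda'),\qquad \cN(B,\lambda)\le\lambda^{-2}\|B\|_{HS}^2,
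\end{equation}
and $\cN(B,0)$ is the rank of $B$. Since $c_N<N$, we have $\cN(A,N)\le k$.

\section{Equilibria with $k$ unstable modes}\label{sec:index}

\subsection{The index controls the distribution of the vortices}

\begin{theorem}\label{th:index}
There is a universal constant $C$ such that the following statements hold for every $N\ge3$ and every equilibrium $v$ of index $k$.
\begin{enumerate}
\item All but at most $Ck$ vortices are at distance at least $1/(40\sqrt N)$ from every other vortex.
\item For every cap $D(y,r)$ and every Lipschitz function $f$ on $S^2$,
\begin{gather*}
\Big|\#(V\cap D(y,r))-\frac{Nr^2}4\Big|\le C\big(1+r\sqrt N+k\big),\\
\Big|\frac1N\sum_jf(v_j)-\int f\,d\sigma\Big|\le C\Big(\frac1{\sqrt N}+\frac kN\Big)\|\nabla f\|_\infty .
\end{gather*}
\item $H(v)-H_N\le C(N+k^2\ln N)$, where $H_N=\min H$.
\item If $V$ is invariant under a finite group $K<\mathrm{O}(3)$, then $1+k\ge C^{-1}\min(|K|^2,N)$.
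\end{enumerate}
\end{theorem}

\begin{remark}
Both terms in the Lipschitz estimate are needed. For any configuration, $f=\dist(\cdot,V)$ gives an error of order at least $N^{-1/2}$. The regular $N$-gon on the equator has $k\le N$ and an error of order $1$. Its energy exceeds $H_N$ by an amount of order $N^2$, so (iii) is sharp for it up to the logarithm.
\end{remark}

\begin{remark}
By (ii), a sequence of equilibria with $k=o(N)$ is uniformly distributed in the limit. By (iv), the polygons, prisms and anti-prisms of \cite{GG}, with or without polar vortices, have index of order $N$ for large $N$. This applies in particular to the anti-prisms, which are stable for the reduced system of that paper.
\end{remark}

The theorem is proved in Subsection \ref{sec:proof-index}, after we obtain local and then global control of $\nabla U$.

\subsection{Regular vortices}

We call a vortex \defn{crowded} if another vortex lies at distance less than $\eps$ from it. Let $D_j=D(v_j,\eps/3)$.

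\begin{proposition}\label{prop:regular}
At most $Ck$ vortices are crowded. All but at most $Ck$ vortices $v_j$ are not crowded and satisfy
\begin{equation}\label{eq:regular}
|\nabla^2U_j(x)|\le C_1N,\qquad|\nabla U_j(x)|\le C_1N|x-v_j|,\qquad x\in D_j,
\end{equation}
where $C_1$ is universal.
\end{proposition}

The vortices in the second statement will be called \defn{regular}. Their caps $D_j$ are disjoint and contain no other vortex. The proof depends on two lemmas, which we establish at the end of this subsection. In both, $z_1,\dots,z_m\in\C$ are distinct, and $B$ is an $m\times m$ matrix with $B_{ij}=(z_i-z_j)^{-2}$ for $i\ne j$ and \emph{arbitrary} diagonal.

\begin{lemma}\label{lem:one}
If the points lie in a disc of radius $\delta$, then $\cN\big(B,1/(8\delta^2)\big)\ge(m-1)/3$.
\end{lemma}

\begin{lemma}\label{lem:many}
Partition $\C$ by a grid of half-open squares $Q$ of side $\delta$, and let $m_Q$ be the number of points in $Q$. Then $\sum_Q(m_Q-1)_+\lesssim\cN\big(B,1/(16\delta^2)\big)$.
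\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Take two stereographic charts centred at antipodal points that are not vortices. Two vortices at distance less than $\eps$ both lie in the region $|z|\le2$ of one of the charts, where $1/2\le\rho\le5/2$. For the vortices in that region, put $B_{ij}=-A_{ij}/(\rho_i\rho_j)$. Then $\cN(B,4N)\le\cN(A,N)\le k$.

Let $\delta=1/(8\sqrt N)=5\eps$, so that $1/(16\delta^2)=4N$. If $|v_i-v_j|<\eps$ in this region, then $|z_i-z_j|<\delta/2$. So $z_i$ and $z_j$ share a square in one of the four grids obtained by shifting a fixed grid of side $\delta$ by the vectors of $\{0,\delta/2\}^2$. By Lemma \ref{lem:many}, at most $Ck$ points share a square with another point. This proves the first statement.

Let $\mathcal U$ be the set of indices of the vortices that are not crowded. By comparison with an integral, for every $i$,
\begin{equation}\label{eq:sums}
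\sum_{j\in\mathcal U\setminus\{i\}}|v_i-v_j|^{-p}\lesssim\eps^{-p},\qquad p=3,4.
\end{equation}
Let $I=\{j\in\mathcal U:|A_{jj}|>C_0N\}$. The off-diagonal part of the principal submatrix of $A$ indexed by $I$ has squared Hilbert--Schmidt norm at most $C|I|N^2$. Applying \eqref{eq:count} to the diagonal part gives
\[
|I|\le\cN(A,N)+C|I|/(C_0-1)^2 .
\]
Hence $|I|\le2k$ if $C_0$ is a large universal constant.

Next, sum \eqref{eq:sums} with $p=3$ over the crowded $i$. By Markov's inequality, at most $Ck$ indices $j\in\mathcal U$ satisfy $\sum_{i\notin\mathcal U}|v_i-v_j|^{-3}>\eps^{-3}$. Discard these indices and those of $I$. For each remaining $j\in\mathcal U$ and $x\in D_j$,
\[
|\nabla^3U_j(x)|\lesssim\sum_{i\ne j}|v_i-v_j|^{-3}\lesssim\eps^{-3},\qquad|\nabla^2U_j(v_j)|\lesssim N,\qquad\nabla U_j(v_j)=0 .
\]
Integrating from $v_j$ gives \eqref{eq:regular}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:one}]
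We may centre the disc at $0$. Let $Z=\operatorname{diag}(z_i)$ and $\mathcal L(X)=Z^2X-2ZXZ+XZ^2$. The map $\mathcal L$ multiplies $X_{ij}$ by $(z_i-z_j)^2$, so $\mathcal L(B)=\mathbf 1\mathbf 1^T-\mathrm{Id}$. Write $B=B_0+B_1$, with $\|B_0\|\le1/(8\delta^2)$ and $B_1$ of rank $n=\cN(B,1/(8\delta^2))$. Then
\[
\mathrm{Id}+\mathcal L(B_0)=\mathbf 1\mathbf 1^T-\mathcal L(B_1).
\]
The left side is invertible because $\|\mathcal L(B_0)\|\le4\delta^2\|B_0\|\le1/2$. The right side has rank at most $1+3n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:many}]
Let $L\ge8$ be an integer to be fixed, and put $\lambda=1/(8\delta^2)$. Split the squares into $L^2$ classes, so that the centres $z_Q$ within a class differ by elements of $L\delta\,\mathbb{Z}^2$. Choose the class that contributes most to $\sum(m_Q-1)_+$, and call its contribution $s$. Keep only the points in the squares of this class with $m_Q\ge2$. There are at most $s$ such squares.

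Let $p_Q=\lfloor(m_Q-1)/12\rfloor$. Let $\Pi_Q$ be the orthogonal projection of $\C^{m_Q}$ onto the subspace
\[
\Big\{u:\ \sum_{z_i\in Q}u_i(z_i-z_Q)^l=0\ \text{ for }0\le l<p_Q\Big\}.
\]
Put $\Pi=\bigoplus\Pi_Q$, and write $\Pi^TB\Pi=B'+B''$, where $B'$ consists of the diagonal blocks. The block of $B'$ indexed by $Q$ differs from that of $B$ by a matrix of rank at most $2p_Q$. So Lemma \ref{lem:one} gives
\[
\cN(B',\lambda)\ge\sum_Q\Big(\frac{m_Q-1}3-2p_Q\Big)\ge\frac s6 .
\]

Now let $Q\ne Q'$ and $d=z_Q-z_{Q'}$. For $z\in Q$ and $z'\in Q'$,
\[
\frac1{(z-z')^2}=\frac1{d^2}\sum_{l,l'\ge0}\gamma_{ll'}\Big(\frac{z-z_Q}{d}\Big)^l\Big(\frac{z'-z_{Q'}}{d}\Big)^{l'},\qquad|\gamma_{ll'}|=(l+l'+1)\binom{l+l'}{l}\le4^{l+l'}.
\]
The projections annihilate the terms with $l<p_Q$ or $l'<p_{Q'}$. Since $4\delta/|d|\le1/2$, the sum of the other terms has modulus at most $4|d|^{-2}2^{-p_Q-p_{Q'}}$. As $m_Q4^{-p_Q}\le12$, the $(Q,Q')$ block of $B''$ has squared Hilbert--Schmidt norm at most $C|d|^{-4}$. Summing, $\|B''\|_{HS}^2\le Cs(L\delta)^{-4}$.

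For a large universal $L$, this gives $\cN(B'',\lambda/2)\le s/12$. By \eqref{eq:count}, $\cN(B,\lambda/2)\ge\cN(B'+B'',\lambda/2)\ge s/12$, and the lemma follows.
\end{proof}

\subsection{The velocity field}

Define the weight
\[
\omega(x)=\sqrt N+\sum_{v_j\text{ regular}}\frac{\mathbf 1_{D_j}(x)}{|x-v_j|}.
\]
If $Z^\eps$ is the $\eps$-neighbourhood of a Borel set $Z\subset S^2$, then
\begin{equation}\label{eq:weight}
\int_Z\omega\,dA\lesssim\sqrt N\operatorname{area}(Z^\eps).
\end{equation}
Indeed, $\int_{D_j}\omega\,dA\lesssim\sqrt N\operatorname{area}(D_j)$, and every $D_j$ that meets $Z$ lies in $Z^\eps$.

\begin{proposition}\label{prop:main}
For every Lipschitz function $f$,
\begin{equation}\label{eq:main}
\Big|\sum_jf(v_j)-N\int f\,d\sigma\Big|\lesssim\int\omega\,|\nabla f|\,dA+k\osc f .
\end{equation}
If $k=0$, then $|\nabla U|\lesssim\omega$ on $S^2\setminus V$.
\end{proposition}

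\begin{proof}
On $S^2\setminus V$, put
\[
E=\nabla U,\qquad t=|E|^2,\qquad\mathsf D=\nabla^2U,\qquad Y=\tfrac N2E-\mathsf DE .
\]
There $\operatorname{tr}\mathsf D=N/2$, so $\mathsf D^2=\frac N2\mathsf D-(\det\mathsf D)\,\mathrm{Id}$. Since the curvature is $1$ and $\Delta U$ is constant, $\dv(\mathsf DE)=|\mathsf D|^2+t$. Using also $\nabla t=2\mathsf DE$, we find
\[
\dv Y=2\det\mathsf D-t,\qquad\langle\nabla t,Y\rangle=2t\det\mathsf D,\qquad\tfrac N2\langle\mathsf DE,E\rangle-t\det\mathsf D=|\mathsf DE|^2 .
\]
Let $h$ be a smooth function vanishing near $0$, and let $g(t)=\frac2N\int_0^tsh'(s)\,ds$. The formulas above give
\[
\dv(hE)=\tfrac N2h+2h'\langle\mathsf DE,E\rangle,\qquad\dv(gY/t)=2g'\det\mathsf D-g,
\]
where $h$ and $g$ are evaluated at $t$. Subtracting, we obtain the identity
\begin{equation}\label{eq:identity}
\dv\Big(hE-\frac gtY\Big)=\frac N2h+g+\frac4Nh'\,|\mathsf DE|^2 .
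\end{equation}
Every term on the right is non-negative when $h$ is non-decreasing.

Let $\Omega$ be the complement of the caps $D_j$ of the regular vortices. By \eqref{eq:regular}, $|E|\lesssim1/|x-v_j|$ on each of these caps. So there is a universal $T_0$ such that $t<T_0N$ on $\partial\Omega$. For $T\in\{T_0N,2T_0N\}$, choose $h$ with $h=0$ on $[0,T]$, $h=1$ on $[2T,\infty)$ and $0\le h'\le2/T$. On $[2T,\infty)$ the function $g$ is then a constant $g_\infty\le8T_0$.

The vector field in \eqref{eq:identity} vanishes near $\partial\Omega$. At small distance $r$ from an irregular vortex, let $e_r$ be the radial unit vector. Then $E=-e_r/r+O(1)$ and $Y/t=e_r/r+O(1)$, with error terms that depend on $v$. So the field equals $-(1+g_\infty)e_r/r+O(1)$. If $N_{\rm irr}\lesssim k$ is the number of irregular vortices, the divergence theorem gives
\begin{equation}\label{eq:flux}
\int_\Omega\Big(\frac N2h+g+\frac4Nh'\,|\mathsf DE|^2\Big)dA=2\pi(1+g_\infty)N_{\rm irr}\lesssim k .
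\end{equation}
The choice $T=T_0N$ shows that
\begin{equation}\label{eq:area}
N\operatorname{area}\big(\Omega\cap\{t\ge2T_0N\}\big)\lesssim k .
\end{equation}
If $k=0$, continuity gives $t\le2T_0N$ on $\Omega$. This proves the last statement of the proposition.

Now take $T=2T_0N$. Let $W=h(t)E$ on $\Omega$ and $W=0$ elsewhere. Then $|E-W|\lesssim\omega$ on the whole sphere. The distributional divergence of $W$ is the measure
\[
\beta=-2\pi\sum_{v_j\text{ irregular}}\delta_{v_j}+\Big(\frac N2h+2h'\langle\mathsf DE,E\rangle\Big)\mathbf 1_\Omega\,dA,
\]
which has total mass zero. We have $2h'|\langle\mathsf DE,E\rangle|\le\frac2Nh'|\mathsf DE|^2+\frac N2th'$ and $th'\le4\cdot\mathbf 1_{\{t\ge T\}}$. So \eqref{eq:flux} and \eqref{eq:area} bound the total variation of $\beta$ by $Ck$. Finally, \eqref{eq:poisson} reads
\[
2\pi\Big(N\sigma-\sum_j\delta_{v_j}\Big)=\dv(E-W)+\beta .
\]
Testing against $f$ gives \eqref{eq:main}.
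\end{proof}

\subsection{Proof of Theorem \ref{th:index}}\label{sec:proof-index}

For the energy estimate we need a crude separation bound that does not depend on $k$.

\begin{lemma}\label{lem:sep}
In every equilibrium, $|v_i-v_j|\ge C^{-1}N^{-3}$ for $i\ne j$.
\end{lemma}

\begin{proof}
Suppose that $r=|v_1-v_2|\le1$. Choose a chart with no vortex at infinity and $|z_1|,|z_2|\le r$. Let $P=\prod_j(z-z_j)$, and let $\|\cdot\|$ be the supremum norm on $|z|\le r$. By \eqref{eq:equil}, $P''(z_j)=2w_jP'(z_j)$ with $|w_j|\le N/2$. Lagrange interpolation gives
\[
P''=\sum_j2w_j\frac{P}{z-z_j}.
\]
One of the circles of radii $r(1+1/N)$ and $r(1+3/N)$ is at distance at least $r/N$ from $z_j$. On both circles, $|P|\le(1+3/N)^N\|P\|\le e^3\|P\|$. By the maximum principle, $\|P/(z-z_j)\|\le e^3N\|P\|/r$, and so $\|P''\|\le e^3N^3\|P\|/r$. On the other hand, $P$ has two zeros in the disc, so the remainder formula for linear interpolation gives $\|P\|\le2r^2\|P''\|$. Hence $2e^3N^3r\ge1$.
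\end{proof}

Let $\eta_x$ be the normalised area measure on $D(x,\eps)$, and let $\mathcal Mf(x)=\int f\,d\eta_x$.

\begin{proof}[Proof of Theorem \ref{th:index}]
Item (i) is contained in Proposition \ref{prop:regular}.

(ii) The Lipschitz estimate follows from \eqref{eq:main} and \eqref{eq:weight}. For a cap, choose functions $0\le f^-\le\mathbf 1_{D(y,r)}\le f^+\le1$ with $|\nabla f^\pm|\lesssim1/\eps$ that agree with the indicator function except within distance $\eps$ of the boundary circle. The $2\eps$-neighbourhood of that circle has area at most $C\eps(r+\eps)$. Apply \eqref{eq:main} and \eqref{eq:weight} to $f^\pm$.

(iii) Let $G^\eps(x,y)=\iint G\,d\eta_x\,d\eta_y$. If $|x-y|>2\eps$, then $G^\eps=G+O(\eps^2)$, because $\Delta G=1/2$ off the diagonal. If $|x-y|\le2\eps$, then $G^\eps=\frac12\ln N+O(1)$.

Consider the pairs of vortices at distance at most $2\eps$. At most $CN$ of them contain a vortex that is not crowded, and for those $G-G^\eps\le C$. At most $Ck^2$ consist of two crowded vortices, and for those $G-G^\eps\le C\ln N$ by Lemma \ref{lem:sep}. Therefore
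\begin{equation}\label{eq:energy}
\sum_{i\ne j}G(v_i,v_j)\le\mathcal E-\frac N2\ln N+C(N+k^2\ln N),\qquad\mathcal E:=\sum_{i,j}G^\eps(v_i,v_j).
\end{equation}

To estimate $\mathcal E$, put $\Psi=\mathcal MU$ and $f=\mathcal M\Psi=\sum_jG^\eps(\cdot,v_j)$. Then $\int f\,d\sigma=0$, $\sum_jf(v_j)=\mathcal E$ and $\int|\nabla\Psi|^2dA=2\pi\mathcal E$. As $G$ is a positive semidefinite kernel, $|f(x)|^2\le G^\eps(x,x)\,\mathcal E\lesssim\mathcal E\ln N$. As $\mathcal M$ commutes with rotations, $|\nabla f|\le\mathcal M|\nabla\Psi|$. Also $\mathcal M\omega\lesssim\sqrt N$ by \eqref{eq:weight}. So \eqref{eq:main} gives
\[
\mathcal E\lesssim\int(\mathcal M\omega)|\nabla\Psi|\,dA+k\sqrt{\mathcal E\ln N}\lesssim\big(\sqrt N+k\sqrt{\ln N}\big)\sqrt{\mathcal E}.
\]
Thus $\mathcal E\lesssim N+k^2\ln N$. The left side of \eqref{eq:energy} equals $2H(v)+\kappa N(N-1)$. We conclude by the known estimate $2H_N=-\kappa N^2-\frac N2\ln N+O(N)$; see \cite{RSZ,BS}.

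(iv) By the classification of the finite subgroups of $\mathrm O(3)$, the group $K$ contains a rotation of order $n\ge|K|/24$. We may assume that $n\ge2$. Let $y\in S^2$ lie on its axis, and put $r=\min(n\eps/7,1)$. The rotation moves every point of $D(y,r)\setminus\{y\}$ by a positive distance less than $\eps$. So all the vortices in this set are crowded, and there are at most $Ck$ of them. By (ii), $Nr^2\lesssim1+r\sqrt N+k$. Hence $\min(n^2,N)\lesssim Nr^2\lesssim1+k$.
\end{proof}

\section{Stable equilibria}\label{sec:stable}

\subsection{Optimal distribution and conditioning}

Let $P$ be the polynomial of degree $N$ whose zeros are the stereographic images of the vortices. Its normalised condition number is given by
\begin{equation}\label{eq:cond}
\mu(P)=\frac{\sqrt{N(N+1)}}2\,\max_i\frac{\big(\int\prod_j|x-v_j|^2\,d\sigma(x)\big)^{1/2}}{\prod_{j\ne i}|v_i-v_j|};
\end{equation}
see \cite[Proposition 2]{ShSm} and \cite{BEMO}. Define also the number variance
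\[
\operatorname{Var}(r)=\int\Big(\#(V\cap D(y,r))-\frac{Nr^2}4\Big)^2d\sigma(y).
\]
The $L^2$ cap discrepancy is $N^{-1}\big(\int_0^2\operatorname{Var}(r)\,r\,dr\big)^{1/2}$.

\begin{theorem}\label{th:stable}
The following statements hold for every stable equilibrium $v$.
\begin{enumerate}
\item $|v_i-v_j|\ge2/\sqrt{N-1}$ for $i\ne j$, and $\dist(x,V)\le C/\sqrt N$ for all $x\in S^2$.
\item For all $f\in H^2(S^2)$ and all $0<r\le2$,
\[
\Big|\frac1N\sum_jf(v_j)-\int f\,d\sigma\Big|\le\frac CN\|\Delta f\|_{L^2},\qquad\operatorname{Var}(r)\le Cr\sqrt N .
\]
In particular, the $L^2$ cap discrepancy is at most $CN^{-3/4}$.
\item Let $\alpha>\sqrt2/8$. There is $N_0$, depending only on $\alpha$, such that for $N\ge N_0$
\begin{equation}\label{eq:product}
N^{-\alpha}\le\frac{e^{-\kappa N}\prod_j|x-v_j|}{\sqrt N\dist(x,V)}\le N^{\alpha},\qquad x\in S^2\setminus V,
\end{equation}
and $\mu(P)\le N^{1/2+2\alpha}$.
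\end{enumerate}
\end{theorem}

\begin{remark}
The orders in (i) are optimal by an area argument. No $N$-point set has a cubature error for $H^2(S^2)$ of smaller order than $1/N$ \cite{BSSW}, or an $L^2$ cap discrepancy of smaller order than $N^{-3/4}$ \cite{Beck}. Estimate \eqref{eq:product} with constants in place of $N^{\pm\alpha}$ is the property on which the construction of \cite{BEMO} is based.
\end{remark}

\begin{corollary}\label{cor:flow}
For almost every initial configuration, the gradient flow $\dot v=-\nabla H(v)$ converges to an equilibrium to which Theorem \ref{th:stable} applies. If $N$ is large enough, the limit satisfies $\mu(P)\le N^{0.86}$.
\end{corollary}

\begin{proof}
The function $H$ is analytic on the collision-free configurations and has compact sublevel sets. So every trajectory converges to an equilibrium \cite{Loj}. The rest of the argument is standard; compare \cite{PP}. An equilibrium with $k>0$ has a neighbourhood in which any trajectory that never leaves lies in a centre-stable manifold of positive codimension. Countably many such neighbourhoods cover these equilibria, and preimages of null sets under the flow are null. So almost every limit is stable. Take $\alpha=0.18$.
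\end{proof}

\subsection{The stress tensor}

From now on $v$ is stable. Every vortex is then regular, and Proposition \ref{prop:main} gives
\begin{equation}\label{eq:speed}
|\nabla U(x)|\lesssim\sqrt N+\frac1{\dist(x,V)} .
\end{equation}
Write $(\cdot)^\circ$ for the trace-free part of a symmetric tensor, and define the \defn{stress tensor}
\[
\mathsf S=\Big(\nabla U\otimes\nabla U-\frac12\nabla^2U\Big)^\circ\qquad\text{on }S^2\setminus V .
\]

\begin{lemma}\label{lem:S}
We have $|\mathsf S|\lesssim N$ and, for every $\varphi\in H^2(S^2)$,
\begin{equation}\label{eq:weak}
\int U\Delta\varphi\,dA=\frac2{N-1}\int\mathsf S:\nabla^2\varphi\,dA .
\end{equation}
\end{lemma}

\begin{proof}
Outside the caps $D_j$, the bound follows from \eqref{eq:speed} and interior estimates for $\Delta U=N/2$ on caps of radius $\eps/6$.

On $D_j$, write $U=G+U_j$ with $G=G(\cdot,v_j)$. At angular distance $\theta$ from $v_j$, both $(\nabla G\otimes\nabla G)^\circ$ and $\frac12(\nabla^2G)^\circ$ have eigenvalue $\frac18\cot^2(\theta/2)$ in the radial direction. So these two terms cancel. All the other terms in $\mathsf S$ are $O(N)$ by \eqref{eq:regular}.

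Away from $V$, we have $\dv(\nabla U\otimes\nabla U)^\circ=\frac N2\nabla U$ and $\dv(\nabla^2U)^\circ=\nabla U$. Thus $\dv\mathsf S=\frac{N-1}2\nabla U$. Since $\mathsf S$ is bounded and $\nabla U$ is integrable, this holds on the whole sphere in the sense of distributions. Testing against $\nabla\varphi$ gives \eqref{eq:weak} for smooth $\varphi$, and the general case follows by density.
\end{proof}

Item (iii) of the theorem needs an explicit bound for the averages of $\mathsf S$. Given $x\in S^2$, let $z$ be a stereographic coordinate centred at $x$, and put $\zeta=\sqrt{N-1}\,z$. Define the complex function $\tau_N$ by
\[
\mathsf S=\tfrac12\RE(\tau_N\,d\zeta^2).
\]
At $x$, the eigenvalues of $\mathsf S$ with respect to the round metric are $\pm(N-1)|\tau_N|/8$.

\begin{proposition}\label{prop:yield}
For every $\delta>0$ there are $R\ge1$ and $N_0$ such that, for every stable equilibrium with $N\ge N_0$ and every $x\in S^2$, the Euclidean average of $\tau_N$ over $|\zeta|<R$ has modulus at most $1/\sqrt2+\delta$.
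\end{proposition}

The proof is given in Section \ref{sec:stress}.

\subsection{Proof of Theorem \ref{th:stable}}

(i) We have $|v_i-v_j|^{-2}=|A_{ij}|\le\|A\|\le c_N$. If a cap of radius $r$ contains no vortex, then $Nr^2\lesssim1+r\sqrt N$ by Theorem \ref{th:index}(ii).

(ii) Bochner's formula gives $\|\nabla^2\varphi\|_{L^2}\le\|\Delta\varphi\|_{L^2}$. Since $U$ has mean zero, Lemma \ref{lem:S} implies that $\|U\|_{L^2}\lesssim1$. The cubature estimate follows, because by \eqref{eq:poisson}
\[
\sum_jf(v_j)-N\int f\,d\sigma=-\frac1{2\pi}\int U\Delta f\,dA .
\]

Let $Y_{\ell m}$ be spherical harmonics, orthonormal for $\sigma$, and put $s_\ell=\sum_m|\sum_jY_{\ell m}(v_j)|^2$. The bound on $U$ says that $\sum_{\ell\ge1}\ell^{-4}s_\ell\lesssim1$. For $L\ge\sqrt N$, sum the heat kernel at time $L^{-2}$ over all pairs of vortices. Its Gaussian upper bound and (i) give $\sum_{\ell\le L}s_\ell\lesssim NL^2$. We use the first estimate for $\ell\le\sqrt N$ and the second on dyadic blocks above $\sqrt N$. This yields
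\[
\sum_{\ell\ge1}\ell^{-3}s_\ell\lesssim\sqrt N .
\]
Let $\theta$ be the angular radius of $D(y,r)$, and let $P_\ell$ be the Legendre polynomials. The Funk--Hecke formula gives $\operatorname{Var}(r)=\sum_{\ell\ge1}\lambda_\ell^2s_\ell$, where
\[
\lambda_\ell=\frac12\int_{\cos\theta}^1P_\ell(t)\,dt=\frac{\sin^2\theta\,P_\ell'(\cos\theta)}{2\ell(\ell+1)} .
\]
The classical bound $|P_\ell'(\cos\theta)|\lesssim\ell^{1/2}(\sin\theta)^{-3/2}$ \cite[Section 7.32]{Sz} shows that $\lambda_\ell^2\lesssim r\ell^{-3}$. Hence $\operatorname{Var}(r)\lesssim r\sqrt N$.

(iii) Fix $\delta>0$, and let $R$ be given by Proposition \ref{prop:yield}. For $y\in S^2$, apply \eqref{eq:weak} to $\varphi=\int G(\cdot,x)\,d\eta_y(x)$. With $\mathsf B=(\nabla^2\varphi)^\circ$, we obtain
\begin{equation}\label{eq:MU}
\mathcal MU(y)=-\frac1{\pi(N-1)}\int\mathsf S:\mathsf B\,dA .
\end{equation}
On $D(y,\eps)$, the function $\varphi$ is radial with constant Laplacian, and $|\mathsf B|\lesssim\eps^{-2}$. Outside this cap, $\varphi-G(\cdot,y)$ is constant. So at a point $x$ with $d=|x-y|>\eps$, the eigenvalues of $\mathsf B$ have modulus at most $d^{-2}$, and $|\nabla\mathsf B|\lesssim d^{-3}$.

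In the chart centred at $x$, the disc $|\zeta|<R$ is a cap $D(x,r_N)$, where $r_N\sim2R/\sqrt N$ does not depend on $x$. By Fubini's theorem, we may replace the integrand in \eqref{eq:MU} at each $x$ by its average over $D(x,r_N)$. The points with $d<4r_N$ then contribute at most $CN(1+\ln R)$ to the integral.

For $d\ge4r_N$, freeze the coefficients of $\mathsf B$ and of the metric at $x$. Using Proposition \ref{prop:yield} and $|\mathsf S|\lesssim N$, we bound the modulus of the average by
\[
\frac{N-1}4\Big(\frac1{\sqrt2}+\delta\Big)\frac1{d^2}+\frac{CNr_N}{d^3}.
\]
Over the region $d\ge4r_N$, we have $\int d^{-2}dA\le\pi\ln N+C$ and $\int r_Nd^{-3}dA\le C$. Therefore
\[
|\mathcal MU(y)|\le\Big(\frac{\sqrt2}8+\frac\delta4\Big)\ln N+C(1+\ln R).
\]

By \eqref{eq:regular} and \eqref{eq:speed}, the function $U-\ln_+\big(\eps/(3\dist(\cdot,V))\big)$ is Lipschitz with constant $C\sqrt N$. Together with (i), this shows that
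\[
U(y)+\ln\big(\sqrt N\dist(y,V)\big)=\mathcal MU(y)+O(1).
\]
Since $\prod_j|y-v_j|=e^{\kappa N-U(y)}$ and $\delta$ is arbitrary, \eqref{eq:product} follows.

Finally, apply \eqref{eq:product} with an exponent $\alpha'\in(\sqrt2/8,\alpha)$. The numerator in \eqref{eq:cond} is at most $Ce^{\kappa N}N^{\alpha'}$. Letting $x\to v_i$, we see that the denominator is at least $e^{\kappa N}N^{1/2-\alpha'}$. So $\mu(P)\le CN^{1/2+2\alpha'}\le N^{1/2+2\alpha}$ for large $N$. \qed

\section{The mean stress of a stable equilibrium}\label{sec:stress}

This section proves Proposition \ref{prop:yield}. We write $\partial,\bar\partial$ for the Wirtinger derivatives, $\xi\cdot\zeta=\RE(\bar\xi\zeta)$, and $\hat f(\xi)=\int f(\zeta)e^{-i\xi\cdot\zeta}dA(\zeta)$ for functions on $\C$.

\subsection{Limit configurations}

For a large universal constant $C_2$, let $\mathcal X$ be the set of pairs $(\Lambda,F)$ with the following properties.
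\begin{itemize}
\item[(a)] The points of $\Lambda\subset\C$ are at mutual distance at least $1$. The function $F(\zeta)+\bar\zeta$ is meromorphic, with simple poles of residue $1$ exactly at $\Lambda$. Moreover, $|F|\le C_2(1+1/\dist(\cdot,\Lambda))$.
\item[(b)] For each $\lambda\in\Lambda$, the function $F_\lambda=F-1/(\zeta-\lambda)$ vanishes at $\lambda$.
\item[(c)] The matrix with entries $\mathcal A_{\lambda\lambda'}=-(\lambda-\lambda')^{-2}$ for $\lambda\ne\lambda'$ and $\mathcal A_{\lambda\lambda}=-\partial F_\lambda(\lambda)$ has norm at most $1$ on $\ell^2(\Lambda)$.
\end{itemize}
By Montel's theorem, $\mathcal X$ is compact for local convergence, and translations act on it continuously. Put $\tau=F^2+\partial F$ on $\C\setminus\Lambda$. Near $\lambda\in\Lambda$,
\[
\tau=\frac{2F_\lambda}{\zeta-\lambda}+F_\lambda^2+\partial F_\lambda .
\]
So (a), (b) and Cauchy's estimates bound $\tau$ uniformly on $\mathcal X$. Its averages over discs are therefore continuous functions on $\mathcal X$. Off $\Lambda$ we have $\bar\partial\tau=-2F$. With $\delta_\Lambda=\sum_\lambda\delta_\lambda$, it follows that, as distributions,
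\begin{equation}\label{eq:dbar}
\bar\partial F=\pi\delta_\Lambda-1,\qquad\bar\partial\tau=-2F .
\end{equation}

\begin{lemma}\label{lem:stationary}
For every translation-invariant probability measure on $\mathcal X$, we have $|\E\tau(0)|\le1/\sqrt2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:yield}]
We first claim that there is $R\geq 1$ such that, for all elements of $\mathcal X$, the average of $\tau$ over $|\zeta|<R$ has modulus at most $1/\sqrt2+\delta/2$. Otherwise, take counterexamples with radii $R_n\to\infty$, and average the Dirac mass at the $n$th one over the translations by vectors of length less than $R_n$. Any weak limit of these measures is invariant and contradicts Lemma \ref{lem:stationary}.

Suppose that the proposition fails for this $R$, along a sequence of stable equilibria with $N\to\infty$. In the corresponding coordinates $\zeta$, let
\[
F_N=-2\partial U=\sum_j\frac1{\zeta-\zeta_j}-\frac N{N-1}\,\frac{\bar\zeta}{1+|\zeta|^2/(N-1)},
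\]
where a vortex at infinity is omitted from the sum. By Theorem \ref{th:stable}(i), whose proof did not use the present proposition, and by \eqref{eq:speed}, a subsequence converges locally to a pair $(\Lambda,F)$ satisfying (a). The equilibrium condition gives (b). By \eqref{eq:A}, the entries of $A/c_N$ converge to those of $\mathcal A$, which gives (c).

The Christoffel symbols in the coordinate $\zeta$ tend to zero locally uniformly. Hence $\tau_N=F_N^2+\partial F_N+o(1)$ converges to $\tau$ off $\Lambda$. It does so boundedly by Lemma \ref{lem:S}. The averages over $|\zeta|<R$ therefore converge, which is a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:stationary}}

Fix $0<r<1/4$ and a smooth radial probability density $\eta_1$ supported in the unit disc. Put
\[
\eta=r^{-2}\eta_1(\cdot/r),\qquad\tilde F=\eta*F,\qquad b=\hat\eta^2,\qquad m(\xi)=\bar\xi/\xi,\qquad\Phi=mb .
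\]
The constants in the terms $O(r^2)$ below do not depend on $r$.

\paragraph{Step 1: smoothing the stress.} We claim that
\begin{equation}\label{eq:smooth}
\E\tau(0)=\E\tilde F(0)^2+O(r^2).
\end{equation}
As $F$ is harmonic off $\Lambda$, the function $\tilde\tau=\tilde F^2+\partial\tilde F$ equals $\tau$ at distance greater than $r$ from $\Lambda$. On the disc of radius $r$ about $\lambda\in\Lambda$, we have $\tilde F=F_\lambda+u$, where $u$ is $1/(\zeta-\lambda)$ times a radial function with values in $[0,1]$. Thus
\[
\tilde\tau-\tau=u^2+\partial u+2F_\lambda\Big(u-\frac1{\zeta-\lambda}\Big).
\]
The first two terms have zero angular mean, and the last one is bounded. Since $\E\partial\tilde F(0)=0$, this proves \eqref{eq:smooth}.

\paragraph{Step 2: the spectral measure.} By \eqref{eq:dbar}, the point process $\Lambda$ has intensity $1/\pi$. Let $\E_0$ be its Palm expectation, which describes the configuration seen from a typical point placed at $0$. Let $\fs/\pi$ be the spectral measure of $\delta_\Lambda-1/\pi$; see \cite{DVJ} for these notions. The measure $\fs$ is positive, even and tempered, and
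\begin{equation}\label{eq:palm}
\E_0\sum_{\lambda\in\Lambda}f(\lambda)=\frac{\hat f(0)}\pi+\int\hat f\,d\fs,\qquad f\in C_c^\infty(\C).
\end{equation}
By \eqref{eq:dbar}, both $\delta_\Lambda-1/\pi$ and $F$ are derivatives of stationary fields. So they have no spectral mass at $\xi=0$, and $F$ is obtained from $\delta_\Lambda-1/\pi$ by the multiplier $2\pi/(i\xi)$. It follows that
\begin{equation}\label{eq:moments}
4\pi\int\frac b{|\xi|^2}\,d\fs=\E|\tilde F(0)|^2<\infty,\qquad4\pi\int\frac b{\xi^2}\,d\fs=\E\tilde F(0)^2 .
\end{equation}

Let $\psi$ be smooth, radial and supported in $|\zeta|<1$. If $0\in\Lambda$, the mean value property gives $(\psi*\partial F)(0)=-\hat\psi(0)\mathcal A_{00}$. The field $\psi*\partial F$ is obtained from $\delta_\Lambda-1/\pi$ by the multiplier $\pi m\hat\psi$. Taking Palm expectations,
\begin{equation}\label{eq:diag}
\pi\int m\hat\psi\,d\fs=-\hat\psi(0)\,\E_0\mathcal A_{00}.
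\end{equation}

\paragraph{Step 3: testing stability with plane waves.} Let $\chi\in C_c^\infty(\C)$ be real, even and of unit $L^2$ norm, and let $\phi=\chi*\chi$. For $q\in\C$, apply (c) to the pair of vectors $\big(\chi(\lambda/R)e^{\pm iq\cdot\lambda}\big)_{\lambda\in\Lambda}$ and take expectations. Campbell's formula gives
\begin{equation}\label{eq:waves}
\Big|\E_0\mathcal A_{00}-\E_0\sum_{\lambda\ne0}\phi(\lambda/R)\frac{e^{-iq\cdot\lambda}}{\lambda^2}\Big|\le1 .
\end{equation}
The smooth function $\mathcal K=(\mathrm{p.v.}\,\zeta^{-2})*\eta*\eta$ vanishes at $0$, equals $\zeta^{-2}$ for $|\zeta|\ge2r$, and has Fourier transform $-\pi\Phi$. So in \eqref{eq:waves} we may replace $\lambda^{-2}$ by $\mathcal K(\lambda)$, include $\lambda=0$, and apply \eqref{eq:palm}.

The factor $\phi(\cdot/R)$ convolves $\Phi$ with an approximate identity. The function $\Phi$ is bounded, rapidly decreasing and continuous off $0$. So we may let $R\to\infty$, provided that $q\ne0$ is not one of the countably many atoms of $\fs$. Using \eqref{eq:diag} with $\psi=\eta*\eta$, and the evenness of $\Phi$ and $\fs$, we obtain $|a(q)|\le1$, where
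\begin{equation}\label{eq:a}
a(q)=\Phi(q)+\frac\pi2\int\big(\Phi(\xi+q)+\Phi(\xi-q)-2\Phi(\xi)\big)\,d\fs(\xi).
\end{equation}

\paragraph{Step 4: long waves.} Let $q=|q|e^{i\theta}\to0$ with $\theta$ fixed. The integrand in \eqref{eq:a}, divided by $|q|^2$, is bounded by $|\xi|^{-2}$ times a rapidly decreasing function, uniformly for $|q|\le1$. This follows from Taylor's formula when $|\xi|>2|q|$, and from the boundedness of $\Phi$ otherwise. By \eqref{eq:moments} and dominated convergence,
\begin{equation}\label{eq:expand}
e^{2i\theta}a(q)=b(q)+\frac\pi2|q|^2\int\Big(e^{4i\theta}\partial^2\Phi+2e^{2i\theta}\partial\bar\partial\Phi+\bar\partial^2\Phi\Big)d\fs+o(|q|^2),
\end{equation}
where the derivatives are taken in $\xi\ne0$. Here $b(q)=1+O(r^2)|q|^2$.

The function $f=\zeta^2\mathcal K-1$ is smooth, is supported in $|\zeta|\le2r$, and satisfies $f(0)=-1$ and $\hat f(0)=O(r^2)$. For $\xi\ne0$ we have $\bar\partial^2\Phi=\hat f/4\pi$. Under the Palm measure, $0$ is the only point of $\Lambda$ in the support of $f$. So \eqref{eq:palm} gives
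\[
\int\bar\partial^2\Phi\,d\fs=-\frac1{4\pi}+O(r^2).
\]
Since $b$ is radial, differentiation gives $\partial\bar\partial\Phi=-b/\xi^2+m\hat\psi$, where $\psi=-\frac14|\zeta|^2(\eta*\eta)$. We have $\hat\psi(0)=O(r^2)$ and $|\mathcal A_{00}|\le1$. So \eqref{eq:diag}, \eqref{eq:moments} and \eqref{eq:smooth} give
\[
\int\partial\bar\partial\Phi\,d\fs=-\frac{\E\tau(0)}{4\pi}+O(r^2).
\]

Put $\gamma=\frac\pi2\int\partial^2\Phi\,d\fs$. Since $\RE(e^{2i\theta}a(q))\le1$, the expansion \eqref{eq:expand} shows that, for every $\theta$,
\begin{equation}\label{eq:trig}
\RE(\gamma e^{4i\theta})-\frac14\RE\big(e^{2i\theta}\E\tau(0)\big)\le\frac18+O(r^2).
\end{equation}
The constant $1/8$ corresponds to Tkachenko's shear modulus. The number $\gamma$ is unknown, but it can be eliminated. We may assume that $\E\tau(0)\ne0$. Choose $\theta_\pm$ with
\[
e^{2i\theta_\pm}\E\tau(0)=-|\E\tau(0)|\,e^{\pm i\pi/4}.
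\]
Then $e^{4i\theta_+}=-e^{4i\theta_-}$. Averaging \eqref{eq:trig} over these two angles gives
\[
\frac{|\E\tau(0)|}{4\sqrt2}\le\frac18+O(r^2).
\]
Letting $r\to0$ completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AOC} Y. Ameur and J. Ortega-Cerd\`a, Beurling--Landau densities of weighted Fekete sets and correlation kernel estimates. \emph{J. Funct. Anal.} 263 (2012).
\bibitem{Aref} H. Aref, P. K. Newton, M. A. Stremler, T. Tokieda and D. L. Vainchtein, Vortex crystals. \emph{Adv. Appl. Mech.} 39 (2003).
\bibitem{Beck} J. Beck, Sums of distances between points on a sphere -- an application of the theory of irregularities of distribution to discrete geometry. \emph{Mathematika} 31 (1984).
\bibitem{BEMO} C. Beltr\'an, U. Etayo, J. Marzo and J. Ortega-Cerd\`a, A sequence of polynomials with optimal condition number. \emph{J. Amer. Math. Soc.} 34 (2021).
\bibitem{BMO} C. Beltr\'an, J. Marzo and J. Ortega-Cerd\`a, A set of points with optimal $L^2$ spherical cap discrepancy. arXiv:2609.27708.
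\bibitem{BS} L. B\'etermin and E. Sandier, Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere. \emph{Constr. Approx.} 47 (2018).
\bibitem{BSSW} J. S. Brauchart, E. B. Saff, I. H. Sloan and R. S. Womersley, QMC designs: optimal order quasi Monte Carlo integration schemes on the sphere. \emph{Math. Comp.} 83 (2014).
\bibitem{CGGL} K. Constantineau, C. Garc\'ia-Azpeitia, L. C. Garc\'ia-Naranjo and J.-P. Lessard, Determination of stable branches of relative equilibria of the $N$-vortex problem on the sphere. arXiv:2309.04320.
\bibitem{DVJ} D. J. Daley and D. Vere-Jones, \emph{An Introduction to the Theory of Point Processes}, Vols. I and II, 2nd ed. Springer, 2003 and 2008.
\bibitem{Dr} P. D. Dragnev, On the separation of logarithmic points on the sphere. In \emph{Approximation Theory X}, Vanderbilt Univ. Press, 2002.
\bibitem{EH} T. Erber and G. M. Hockney, Equilibrium configurations of $N$ equal charges on a sphere. \emph{J. Phys. A} 24 (1991).
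\bibitem{GG} C. Garc\'ia-Azpeitia and L. C. Garc\'ia-Naranjo, Platonic solids and symmetric solutions of the $N$-vortex problem on the sphere. \emph{J. Nonlinear Sci.} 32 (2022), 39; arXiv:2011.12243.
\bibitem{GH} C. Garc\'ia-Azpeitia and T. Hudson, Curve-supported concentrations of vortices and screw dislocations subject to confinement. arXiv:2611.03866.
\bibitem{GR} L. Greengard and V. Rokhlin, A fast algorithm for particle simulations. \emph{J. Comput. Phys.} 73 (1987).
\bibitem{Kab} R. Kabra et al., A linear-time construction on $\mathbb S^2$ achieving a sublinear energy gap on Smale's seventh problem. arXiv:2611.15783.
\bibitem{KKM} T. Kailath, S.-Y. Kung and M. Morf, Displacement ranks of matrices and linear equations. \emph{J. Math. Anal. Appl.} 68 (1979).
\bibitem{K} L. G. Kurakin, On the nonlinear stability of regular vortex polygons and polyhedrons on a sphere. \emph{Chaos} 14 (2004).
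\bibitem{LMR} F. Laurent-Polz, J. Montaldi and M. Roberts, Point vortices on the sphere: stability of symmetric relative equilibria. \emph{J. Geom. Mech.} 3 (2011).
\bibitem{Loj} S. {\L}ojasiewicz, Sur les trajectoires du gradient d'une fonction analytique. \emph{Seminari di Geometria 1982--1983}, Univ. Bologna, 1984.
\bibitem{MM} J. Marzo and A. Mas, Discrepancy of minimal Riesz energy points. \emph{Constr. Approx.} 54 (2021).
\bibitem{OAI} OpenAI, Triangular minimality for planar Coulomb renormalized energy. Preprint, github.com/openai/math, 2026.
\bibitem{PP} I. Panageas and G. Piliouras, Gradient descent only converges to minimizers: non-isolated critical points and invariant regions. \emph{Proc. ITCS}, 2017.
\bibitem{Pom} P. Pomaro, Octahedrally and icosahedrally symmetric solutions of the $N$-vortex problem on the sphere. arXiv:2611.23270.
\bibitem{RSZ} E. A. Rakhmanov, E. B. Saff and Y. M. Zhou, Minimal discrete energy on the sphere. \emph{Math. Res. Lett.} 1 (1994).
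\bibitem{Rob} G. E. Roberts, Morse theory and relative equilibria in the planar $n$-vortex problem. \emph{Arch. Ration. Mech. Anal.} 228 (2018).
\bibitem{RNS} S. Rota Nodari and S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems. \emph{Int. Math. Res. Not.} (2015).
\bibitem{SS} E. Sandier and S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}. Birkh\"auser, 2007.
\bibitem{Ser} S. Serfaty, Stability in 2D Ginzburg--Landau passes to the limit. \emph{Indiana Univ. Math. J.} 54 (2005).
\bibitem{ShSm} M. Shub and S. Smale, Complexity of Bezout's theorem III. Condition number and packing. \emph{J. Complexity} 9 (1993).
\bibitem{Sm} S. Smale, Mathematical problems for the next century. \emph{Math. Intelligencer} 20 (1998).
\bibitem{Sperb} R. Sperb, \emph{Maximum Principles and Their Applications}. Academic Press, 1981.
\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed. Amer. Math. Soc., 1975.
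\bibitem{Tk} V. K. Tkachenko, Stability of vortex lattices. \emph{Sov. Phys. JETP} 23 (1966).
\end{thebibliography}

\end{document}
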